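\documentclass[11pt,letterpaper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\PSPACE}{\mathsf{PSPACE}}
\newcommand{\PP}{\mathsf{PP}}
\newcommand{\GapP}{\mathsf{GapP}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Polynomial space and the simple modules of $S_n$ and $\GL_n(\FF_q)$}
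\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that computing the formal characters of the simple modules $D^\lambda$ of the symmetric groups is $\PSPACE$-complete, the characteristic being part of the input. We also prove that, unless $\PP=\PSPACE$, there is no combinatorial formula, even with signs, for $\dim D^\lambda$, for the decomposition numbers of $S_n$, or, for any fixed $q$, for the dimensions of the simple unipotent modules of $\GL_n(\FF_q)$. Under the same hypothesis, no polynomial-time rule selects a basis of the simple quotient from the standard basis of a Specht module, or from Andrews's basis of a unipotent Specht module. The main step realizes the rank modulo an odd prime of any sum of tensor products of symmetric $2\times2$ matrices as the multiplicity of a parity sheaf on a flag variety of polynomial dimension.
\end{abstract}
\maketitle

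\section{Introduction}

The Specht module $S^\lambda$ of the symmetric group $S_n$ has a basis indexed by standard tableaux, and the hook formula gives its dimension. In characteristic $\ell>0$ the simple modules are the heads $D^\lambda$ of the Specht modules with $\lambda$ $\ell$-regular~\cite{James78}. Determining their dimensions and characters is the central problem in the modular representation theory of $S_n$. Each dimension is the rank modulo $\ell$ of a Gram matrix, but this matrix can be exponentially large.

The group $\GL_n(\FF_q)$ has unipotent Specht modules $S_q^\lambda$, with simple heads $D_q^\lambda$ in every characteristic $\ell\nmid q$~\cite{James84}. Dipper and James~\cite{DJ} asked for bases of the $S^\lambda_q$ as a step toward understanding the $D_q^\lambda$. Andrews~\cite{And} has constructed an explicit basis, indexed by semistandard tableaux and coset representatives, and has shown that a subfamily of it maps to a basis of $D_q^\lambda$.

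The first open question in~\cite{And} asks for a rule that selects this subfamily. The same question is open for $S_n$. Such a rule would express the dimension of the simple module as the number of objects of some easily recognized kind. In this paper we show that no such expression exists, even as a signed count, unless the complexity classes $\PP$ and $\PSPACE$ coincide. These classes are expected to differ; their equality would collapse the counting hierarchy to its first level.

\medskip
\noindent\textbf{Results.} Partitions are given by their diagrams, so ``polynomial'' means polynomial in $n$. In the first three statements the prime $\ell$ is part of the input.
\begin{itemize}
\item Computing a coefficient of the formal character of $D^\lambda$ is $\PSPACE$-complete (Theorem~\ref{thmchar}). This holds already for $n<\ell^2$, where all defect groups are abelian.
\item Unless $\PP=\PSPACE$, there is no signed counting formula for $\dim D^\lambda$, for the decomposition numbers $[S^\mu:D^\lambda]$, or, with $q$ fixed, for $\dim D_q^\lambda$ (Theorem~\ref{thmdim}).
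\item Unless $\PP=\PSPACE$, no polynomial-time rule selects a basis of $D^\lambda$ or of $D^\lambda_q$ from the bases above (Corollary~\ref{correrule}).
\item For each fixed odd prime $\ell$, the multiplicities of parity sheaves on flag varieties of type $A$ are $\PSPACE$-hard to compute (Theorem~\ref{thmuniv} and Lemma~\ref{lemrank}). The $\ell$-Kazhdan--Lusztig polynomials have no signed counting formula unless $\PP=\PSPACE$ (Theorem~\ref{thmdim}).
\end{itemize}

\medskip
\noindent\textbf{Relation to earlier work.} The closest result is Williamson's~\cite{Wil}. He realized certain structure constants of Schubert calculus as $1\times1$ intersection forms, and so disproved James's conjecture and the expected bound in Lusztig's conjecture; see also~\cite{HW}. The strategy of building a prescribed intersection form and transporting it to representation theory comes from that paper. A structure constant is itself given by a signed count, so $1\times1$ forms cannot give our conclusions. We construct intersection forms of exponential size and prescribe all their entries modulo $\ell$. The smallest interesting case of the construction gives the $2$-torsion for $\GL_8$ familiar from~\cite{KS,WB}. We rely on the theory of parity sheaves of Juteau, Mautner, and Williamson~\cite{JMW} and on the tilting character formula of Riche and Williamson~\cite{RW}.

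The use of complexity classes to exclude combinatorial interpretations follows Ikenmeyer, Pak, and Panova~\cite{IPP}, who treat squares of ordinary characters of $S_n$. Those numbers do have a signed formula, by the Murnaghan--Nakayama rule. Our encoding of polynomials by products of linear forms is a variant of Valiant's reductions to the permanent~\cite{Val}. Reachability by single-bit moves was studied as a $\PSPACE$-complete problem in~\cite{GKMP}.

\medskip
\noindent\textbf{Organization.} Section~\ref{secback} collects the results we quote, and Section~\ref{secmain} states the theorems. Section~\ref{secrank} gives a hard rank problem. Sections~\ref{secsite}--\ref{secforms} realize it by intersection forms. Section~\ref{secsym} passes to the symmetric group, and Sections~\ref{secchar} and~\ref{secdim} treat characters and dimensions. Section~\ref{secfurther} records what is not proved.

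\section{Background}\label{secback}

\subsection{The symmetric group}

Let $\ell$ be a prime. For $\bi\in\FF_\ell^n$ and an $\FF_\ell S_n$-module $D$, let $D_\bi$ be the simultaneous generalized eigenspace of the Jucys--Murphy elements $J_1,\dots,J_n$ with eigenvalues $\bi$. The numbers $\dim D_\bi$ form the \emph{formal character} of $D$. They are additive on exact sequences, and $\dim S^\mu_\bi$ is the number of standard tableaux of shape $\mu$ with residue sequence $\bi$~\cite{Kle}.

A partition $\mu$ with at most $N$ parts is determined by its \emph{beads} $b_i=\mu_i+N-i$, $1\le i\le N$. If $N<\ell$, then $\mu$ is $\ell$-regular. We use the following facts.
\begin{itemize}
\item[(D1)] If $[S^\mu:D^\lambda]\ne0$, then $\lambda\trianglerighteq\mu$, and the beads of $\lambda$ and $\mu$ have the same multiset of residues. If $\lambda$ and $\mu$ have at most $N<\ell$ parts, then $[S^\mu:D^\lambda]$ is the multiplicity $(T(\lambda):\Delta(\mu))$ of a Weyl module in an indecomposable tilting module of the algebraic group $\GL_N$~\cite{James78,Erd}.
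\item[(D2)] Let $\ell>N$. Index the dominant alcoves by the elements $w$ of the affine Weyl group that are shortest in $S_Nw$. For linked weights $\mu,\lambda$ in the alcoves $v,w$,
\[
(T(\lambda):\Delta(\mu))=\sum_{u\in S_N}(-1)^{\len(u)}\,d^{\rm aff}_{uv,w},
\]
where $d^{\rm aff}_{v,w}$ is the total dimension of the stalk at $v$ of the indecomposable parity sheaf labeled $w$ on the affine flag variety, with coefficients in characteristic $\ell$~\cite{RW}.
\item[(D3)] Let $\mu$ be $\ell$-regular, and list the residues of its boxes ladder by ladder. Every standard tableau with this residue sequence has shape $\trianglelefteq\mu$. The number with shape $\mu$ is the product of the factorials of the ladder sizes~\cite[\S6]{LLT}.
\end{itemize}

\subsection{Unipotent modules}

We label $S^\lambda_q$ and $D^\lambda_q$ as in~\cite{And}, so $S_q^{(n)}$ is the Steinberg module. For an integer $Q\ge1$ put $[b]=1+Q+\dots+Q^{b-1}$ and $[b]!=[1]\cdots[b]$.
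\begin{itemize}
\item[(G1)] Let $Q\equiv1\pmod\ell$ be a prime power, and let $\mu$ have fewer than $\ell$ parts. The composition factors of $S_Q^{\mu'}$ are the $D_Q^{\lambda'}$ with $\lambda\trianglerighteq\mu$, with multiplicities $[S^\mu:D^\lambda]$~\cite{Jam86,DJ89}.
\item[(G2)] If $\mu\vdash n$ has beads $b_1>\dots>b_N$, the hook formula can be written
\[
\dim S_Q^{\mu'}=Q^{-\binom N3}\,[n]!\,\det\bigl([b_i]^{N-k}/[b_i]!\bigr)_{1\le i,k\le N}.
\]
For $Q=1$ the right side is $\dim S^\mu$.
\item[(G3)] If $e$ is the multiplicative order of $q$ modulo $\ell$ and $\nu\vdash n$, then
\[
\dim D_q^{e\nu}=\dim D_{q^e}^{\nu}\cdot\prod_{1\le i<en,\ e\nmid i}(q^i-1).
\]
\end{itemize}
Here is the derivation of (G3). By~\cite[\S5.5]{BDK}, $\dim D_q^\nu=\sum_\kappa w_\kappa(q)\dim L_q(\nu)_\kappa$. In this formula $\kappa$ runs over the compositions of $n$, $L_q(\nu)$ is the simple $q$-Schur algebra module of highest weight $\nu$, and $w_\kappa(q)$ is the product of the $q^i-1$ over those $1\le i<n$ that are not partial sums of $\kappa$. The module $L_q(e\nu)$ is the Frobenius twist of the classical module $L_1(\nu)$~\cite[\S3.2]{Don}, so its weights are those of $L_1(\nu)$ multiplied by $e$. Finally, $w_{e\kappa}(q)/w_\kappa(q^e)$ is the product in (G3).

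\begin{example}
For $q=2$ and $\ell=3$, (G3) gives $\dim D_2^{(4)}=4\cdot7=28$ and $\dim D_2^{(2,2)}=1\cdot7=7$. These are the values computed in~\cite{And}.
\end{example}

\subsection{Parity sheaves}

Let $s_1,\dots,s_{N-1}$ be the simple reflections of $S_N$. A \emph{word} is a sequence $\bI=(I_1,\dots,I_h)$ in which each letter $I_t$ is a set $\{s_j\}$ or $\{s_j,s_{j+1}\}$. We write $|\bI|=h$, and $W_{I_t}$ for the subgroup generated by $I_t$. Fix a complete flag $\Phi_0$ in $\CC^N$, with stabilizer $B$ and Schubert cells $Y_y$, $y\in S_N$. Let $X(\bI)$ be the smooth projective variety of chains $(\Phi_0,\dots,\Phi_h)$ of complete flags in which $\Phi_t$ differs from $\Phi_{t-1}$ at most in the dimensions $j$ with $s_j\in I_t$. Let $\pi$ send a chain to $\Phi_h$.

We use the following results of~\cite[\S\S2--4]{JMW}, with coefficients in $\FF_\ell$.
\begin{itemize}
\item[(P1)] The fibers of $\pi$ have no odd cohomology, and $R\pi_*\FF_\ell$ is a direct sum of shifts of indecomposable parity sheaves $\mathcal E_y$. Let $\mult_y(\bI)$ be the number of summands that are shifts of $\mathcal E_y$.
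\item[(P2)] Let $o\in Y_y$, and let $\Sigma$ be a small transversal slice meeting $\overline{Y_y}$ only at $o$. Then $X_\Sigma=\pi^{-1}(\Sigma)$ is smooth, say of complex dimension $d$, and contains $F=\pi^{-1}(o)$. The number $\mult_y(\bI)$ is the sum of the ranks of the intersection pairings $H_i(F;\FF_\ell)\times H_{2d-i}(F;\FF_\ell)\to\FF_\ell$ in $X_\Sigma$.
\item[(P3)] The restriction of an indecomposable parity sheaf to an open union of cells is indecomposable or zero.
\end{itemize}

Let $d_{yz}$ be the total dimension of the stalk of $\mathcal E_z$ on $Y_y$. This is the value at $1$ of the $\ell$-Kazhdan--Lusztig polynomial. The matrix $(d_{yz})$ is unitriangular for the Bruhat order; let $(c_{yz})$ be its inverse. Let $\chi_\bI(z)$ be the number of factorizations $z=w_1\cdots w_h$ with $w_t\in W_{I_t}$. Counting torus-fixed points shows that $\chi_\bI(z)$ is the Euler characteristic of a fiber over $Y_z$. So (P1) gives $\chi_\bI(y)=\sum_zd_{yz}\mult_z(\bI)$, that is,
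\begin{equation}\label{eqmult}
\mult_y(\bI)=\sum_{z\in S_N}c_{yz}\,\chi_\bI(z).
\end{equation}

\subsection{Signed counting formulas}

A function $f$ on strings belongs to $\GapP$ if $f(x)=\sum_ug(x,u)$, where $u$ runs over the binary strings of some length polynomial in $|x|$, and the integer $g(x,u)$ is computable in polynomial time. This is what we mean by a \emph{signed counting formula}. The class $\GapP$ is closed under uniform sums of exponentially many terms and uniform products of polynomially many factors. The class $\PP$ consists of the languages $\{x:f(x)\ge0\}$ with $f\in\GapP$~\cite{FFK}. It is contained in $\PSPACE$, the class of languages decidable in polynomial space. When $\ell$ is an input, it is written in unary.

\section{The main theorems}\label{secmain}

\subsection{The statements}

\begin{theorem}[Formal characters]\label{thmchar}
The function $(\ell,\lambda,\bi)\mapsto\dim D^\lambda_\bi$ is computable in polynomial space. Every language in $\PSPACE$ can be decided in polynomial time from two of its values, both with $|\lambda|<\ell^2$.
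\end{theorem}

\begin{theorem}[Dimensions and decomposition numbers]\label{thmdim}
If any one of the following functions belongs to $\GapP$, then $\PP=\PSPACE$.
\begin{enumerate}
\item[(a)] $(\ell,\lambda)\mapsto\dim D^\lambda$.
\item[(b)] $(\ell,\lambda)\mapsto\dim D^\lambda_q$, for a fixed prime power $q$ and $\ell\nmid q$.
\item[(c)] $(\ell,\lambda,\mu)\mapsto[S^\mu:D^\lambda]$.
\item[(d)] $(y,z)\mapsto d_{yz}$, for a fixed odd prime $\ell$ and permutations $y,z$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Selection rules]\label{correrule}
Assume $\PP\ne\PSPACE$. There is no polynomial-time test which, given $\ell$, $\lambda$, and a standard tableau, selects standard polytabloids whose images form a basis of $D^\lambda$. For each fixed $q$, there is no such test selecting a basis of $D_q^\lambda$ from the basis of $S_q^\lambda$ in~\cite{And}.
\end{corollary}
\begin{proof}
Both bases are indexed by strings of polynomial length that can be recognized in polynomial time. A test would put the function (a) or (b) in $\GapP$.
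\end{proof}

These results come from a statement about flag varieties. A \emph{tensor sum} of size $(r,m)$, with $m\ge2$, is an expression
\[
M=\sum_{j=1}^rM_{j1}\otimes\dots\otimes M_{jm},
\]
in which the $M_{ji}$ are symmetric $2\times2$ matrices. It describes a matrix with $2^m$ rows.

\begin{theorem}[Universality]\label{thmuniv}
Let $\ell$ be an odd prime and $M$ a tensor sum of size $(r,m)$ over $\FF_\ell$. In time polynomial in $r$, $m$, and $\log\ell$, one can construct an integer $N=O(rm\log\ell)$, a word $\bI$ for $S_N$ with $|\bI|=O(N^2)$, and $y\in S_N$ such that
\[
\mult_y(\bI)=\rank M.
\]
\end{theorem}

\subsection{Outline of the proof}
\begin{enumerate}
\item (Section~\ref{secrank}) Comparing the ranks of two tensor sums is $\PSPACE$-hard.
\item (Section~\ref{secsite}) A degeneration of $\Fl(\CC^3)$ has three components. Their intersection numbers, twisted by Chern classes, give an arbitrary symmetric $2\times2$ matrix.
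\item (Sections~\ref{secarray} and~\ref{secforms}) We build a word whose fiber is a product of $m$ of these degenerations and many small flag varieties. Only its top homology contributes to (P2). The small flag varieties therefore add no rows to the intersection form, and we use them to prescribe its entries.
\item (Sections~\ref{secsym}--\ref{secdim}) For $\ell>N$, the $c_{yz}$ are coefficients in the expansion of a simple module in Specht modules. We recover the sum~\eqref{eqmult} from a formal character, and also from dimensions by interpolation.
\end{enumerate}

\section{A hard rank problem}\label{secrank}

\begin{lemma}\label{lemrank}
Let $\cL\in\PSPACE$. From a string $x$ one can compute in polynomial time two tensor sums $M_0,M_1$ over $\ZZ$ such that, over every field, $x\in\cL$ if and only if $\rank M_1\le\rank M_0$.
\end{lemma}
\begin{proof}
Take a polynomial-space machine for $\cL$ that always halts. One step of the machine is computed by a Boolean circuit of polynomial size. It is therefore performed by one pass through a list of instructions
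\[
p_a\leftarrow\mathrm{NAND}(p_b,p_c),\qquad a\notin\{b,c\},
\]
on polynomially many bits, some of which are scratch space. We may assume that the first instruction writes a scratch bit, and that after each pass two designated bits say whether the machine has halted and whether it has accepted. By repeating the last instruction, make the length of the list a power of two. Add a counter that points to the current instruction and is written in a cyclic Gray code, so that advancing it changes one bit.

A \emph{state} is an element $v\in\{0,1\}^m$ giving all these bits. It is \emph{terminal} if the counter points to the first instruction and the halting bit is $1$. Any other state has a successor $v^+$: flip $p_a$ if the current instruction would change it, and advance the counter otherwise. The nonterminal states are a disjoint union of polynomially many subcubes, on each of which one specified bit, of specified value, is flipped.

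Let $\varepsilon_v$ be the standard basis vector of the state $v$, and put
\[
\Lambda=\sum_{v\text{ nonterminal}}(\varepsilon_v-\varepsilon_{v^+})(\varepsilon_v-\varepsilon_{v^+})^T.
\]
Each subcube contributes one tensor product. Its factor at the flipped bit is $\left(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\right)$, and its other factors are diagonal. Let $\Pi$ be the coordinate projection onto the accepting terminal states, and let $v_0$ be the initial state. Then $M_0=\Lambda+\Pi$ and $M_1=M_0+\varepsilon_{v_0}\varepsilon_{v_0}^T$ are tensor sums.

Both matrices are block diagonal for the components of the graph with edges $\{v,v^+\}$, and they differ only on the component of $v_0$. This component contains a terminal state, so it is a tree and contains exactly one. The Laplacian of a tree is singular, and its diagonal cofactors are $1$. Over every field it thus has corank one, and adding $1$ to any one diagonal entry makes it invertible. If $x\in\cL$, the block of $M_0$ is already invertible, and $\rank M_1\le\rank M_0$. If $x\notin\cL$, then $\rank M_1=\rank M_0+1$.
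\end{proof}

\section{A degenerate flag variety}\label{secsite}

On the variety $\Fl(V)$ of complete flags $\varphi$ in a space of dimension $d$, put
\[
\alpha=c_1(\varphi_1^*),\qquad\beta=c_1(V/\varphi_{d-1}).
\]
For $d=1$ both classes vanish. For $d=2$ both are the class of a point. For $d=3$ we have $\alpha^3=\beta^3=0$ and $\int\alpha^2\beta=\int\alpha\beta^2=1$.

Let $U$ be a four-dimensional space, with a line $K$ and a hyperplane $A\supset K$. Put $A'=U/K$. The natural map $\eta:A\to A'$ has kernel $K$ and image $H=A/K$. Define
\[
Z=\{(\varphi,\varphi')\in\Fl(A)\times\Fl(A'):\ \eta\varphi_u\subseteq\varphi'_u\text{ for }u=1,2,3\}.
\]
The map $\eta$ induces a section $\eta_u$ of the line bundle $\Hom(\varphi_u/\varphi_{u-1},\varphi'_u/\varphi'_{u-1})$. Let $\delta_u$ be the first Chern class of this bundle and $Z_u$ the zero locus of $\eta_u$. Write $\alpha,\beta$ for the classes of $\Fl(A)$, and $\alpha',\beta'$ for those of $\Fl(A')$.

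\begin{lemma}\label{lemsite}
The irreducible components of $Z$ are the smooth threefolds $Z_1,Z_2,Z_3$. For $\omega=t_{12}\beta'+t_{13}\alpha'+t_{23}\alpha$, the matrix
\[
G(\omega)=\Bigl(\int_{Z_u}\delta_v\,\beta\,\omega\Bigr)_{1\le u,v\le3}
\]
is symmetric, has entries $t_{uv}$ above the diagonal, and has zero row sums.
\end{lemma}
\begin{proof}
Since $\eta_1\eta_2\eta_3=\det\eta=0$, the $Z_u$ cover $Z$. Each is a tower of three projective line bundles.
\begin{itemize}
\item On $Z_1$ we have $\varphi_1=K$. Choose $\varphi_2\supset K$, then $\varphi_2'\supset\eta\varphi_2$, then $\varphi_1'\subset\varphi_2'$.
\item On $Z_2$ we have $K\subset\varphi_2$ and $\varphi_1'=\eta\varphi_2$. Choose $\varphi_2$, then $\varphi_1$ and $\varphi_2'$.
\item On $Z_3$ we have $\varphi_2'=H$. Choose $\varphi_1'\subset H$, then $\varphi_1\subset\eta^{-1}\varphi_1'$, then $\varphi_2\supset\varphi_1$.
\end{itemize}
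For $v\ne u$, the equation $\eta_v=0$ on $Z_u$ is the linear equation prescribing one of these three choices. So $\eta_v$ vanishes to order one, and the $(u,v)$ entry is $\int_{Z_u\cap Z_v}\beta\omega$.

On each surface $Z_u\cap Z_v$ the plane $\varphi_2$ moves in the pencil through $K$, and $\beta$ is the class of the curve on which $\varphi_2$ is fixed. This curve is a line along which a single subspace moves: $\varphi_2'$ for $Z_1\cap Z_2$, $\varphi_1'$ for $Z_1\cap Z_3$, and $\varphi_1$ for $Z_2\cap Z_3$. These three lines are dual to $\beta',\alpha',\alpha$, which gives the entries off the diagonal. The row sums vanish because $\delta_1+\delta_2+\delta_3=0$.
\end{proof}

Consequently, for every symmetric $2\times2$ matrix $M$ there is a unique $\omega$ with
\begin{equation}\label{eqG}
G(\omega)=PMP^T,\qquad P=\begin{pmatrix}1&0\\0&1\\-1&-1\end{pmatrix}.
\end{equation}

\section{Arrays and their intersection forms}\label{secarray}

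\subsection{The polynomial of an array}

\begin{definition}
An \emph{array} is a finite set of cells in a rectangular grid, each assigned a dimension $1$, $2$, or $3$. Some cells of dimension $3$ are \emph{marked}. The row of a marked cell must contain exactly two other cells, one on each side, both of dimension $2$. A \emph{link} is a pair $(e,f)$ of consecutive cells in a row or column, with $e$ to the left of or above $f$.
\end{definition}

Attach to each unmarked cell $e$ a space $V_e$ of the assigned dimension, with classes $\alpha_e,\beta_e$ on $\Fl(V_e)$. Attach to the marked cells $i=1,\dots,m$ indeterminates $\alpha_i,\beta_i,\alpha_i',\beta_i'$. The \emph{polynomial of the array} is
\[
\Theta=\int_{\prod_e\Fl(V_e)}\ \prod_{\text{links }(e,f)}(\beta_e+\alpha_f),
\]
where a marked cell uses its primed indeterminates in row links and its unprimed ones in column links. The \emph{degree} of the array is the number of links minus $\sum_e\dim\Fl(V_e)$, the sum being over unmarked cells.

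\begin{theorem}[The form of an array]\label{thmarray}
Consider an array of degree $2m$ with $m$ marked cells, and let $N$ be the sum of the dimensions of its cells plus $m$. One can construct in polynomial time a word $\bI$ for $S_N$, of length $O(N^2)$, and $y\in S_N$ such that $\mult_y(\bI)$ is the rank over $\FF_\ell$ of
\begin{equation}\label{eqform}
\Bigl(\int_{Z_{u_1}\times\dots\times Z_{u_m}}\Theta\,\prod_{i=1}^m\delta_{i,v_i}\Bigr)_{u,v\in\{1,2,3\}^m}.
\end{equation}
Here $\alpha_i,\beta_i,\alpha_i',\beta_i',\delta_{i,v}$ are the classes of Section~\ref{secsite} on the $i$th factor.
\end{theorem}

\begin{example}
Take a $2\times2$ array of unmarked cells of dimension $2$, with point classes $a,b$ in the first row and $c,d$ in the second. Then $N=8$ and $\Theta=\int(a+b)(c+d)(a+c)(b+d)=2$. The multiplicity is $0$ for $\ell=2$ and $1$ otherwise.
\end{example}

\subsection{The word}

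Two partial flags $R,C$ in a space $V$ have bigraded pieces
\[
(R_i\cap C_j)/(R_{i-1}\cap C_j+R_i\cap C_{j-1}).
\]
Reading these pieces by rows refines $R$, and reading them by columns refines $C$. A complete flag in each piece therefore gives a complete flag refining $R$ and another refining $C$.

\begin{lemma}\label{lemtransport}
Let $\sigma$ be the shortest permutation in the double coset that gives the relative position of $R$ and $C$, and fix a reduced word for $\sigma$. Consider the chains of complete flags along this word that start at a refinement of $R$ and end at a refinement of $C$. They correspond bijectively to the choices of a complete flag in each bigraded piece. The ends of a chain are the row reading and the column reading of the corresponding choice.
\end{lemma}
\begin{proof}
The relative position of the ends is at most $\sigma$ and lies in the double coset of $\sigma$. So it equals $\sigma$, and the ends determine the chain. The two readings of any choice have relative position $\sigma$. Any other pair of ends is the image of such a pair under some $g\in\GL(V)$. This $g$ fixes $R$ and $C$, so it takes the readings of one choice to the readings of another.
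\end{proof}

For each marked cell take a copy of $K\subset A\subset U$. Choose a basis of $U$ adapted to these subspaces. Let $K'$ be the coordinate complement of $A$, and identify $A'$ with the coordinate complement of $K$. Let $V=\CC^N$ be the direct sum of all the $V_e$ and all the copies of $U$. An ordered decomposition of $V$ defines a partial flag by taking partial sums. We define four such flags.
\begin{itemize}
\item $R$ lists the rows from top to bottom, with $U$ in each marked cell.
\item $E$ refines $R$ by listing each row from left to right. In a marked row with outer cells $V_-,V_+$, it lists instead $K,V_-,A',V_+$.
\item For $C$, put $A$ in each marked cell. Put its $K'$ in the same row, in a new column of its own immediately to the right. Then $C$ lists the columns from left to right.
\item $\Psi$ refines $C$ by listing each column from top to bottom.
\end{itemize}
The new columns create no links. The column reading of $(R,C)$ is $\Psi$. The row reading agrees with $E$ on unmarked rows, and is $V_-,A,K',V_+$ on a marked row. Let $\sigma$ be the shortest permutation for $(R,C)$.

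A marked row has dimension $8$; within it we number the simple reflections $s_1,\dots,s_7$. The word $\bI$ has seven parts:
\begin{enumerate}
\item for each graded piece of $E$ of dimension at least $2$, the set of simple reflections inside it;
\item for each row link, the simple reflection at the corresponding step of $E$ (in a marked row these are $s_3$ and $s_6$);
\item in each marked row, $s_1,s_2$;
\item in each marked row, $s_3,s_4,s_5$;
\item a reduced word for $\sigma$;
\item for each column link, the simple reflection at the corresponding step of $\Psi$;
\item for each graded piece of $\Psi$ of dimension at least $2$, the set of simple reflections inside it.
\end{enumerate}
Let $y$ be the longest permutation in the double coset of $(E,\Psi)$. Choose $\Phi_0$ refining $E$ and a point $o\in Y_y$ refining $\Psi$.

\subsection{The fiber}

Write $\Phi^{(t)}$ for the flag of a chain at the end of part $t$.

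\begin{lemma}\label{lemfiber}
On $F=\pi^{-1}(o)$ we have $\Phi^{(1)}=\Phi^{(2)}$ and $\Phi^{(5)}=\Phi^{(6)}$, and
\[
F\cong\prod_{e\text{ unmarked}}\Fl(V_e)\times Z^m.
\]
The flags $\Phi^{(1)}$ and $\Phi^{(6)}$ induce the same flag on each $V_e$. At a marked cell, $\Phi^{(1)}$ induces $\varphi'$ on $A'$, and $\Phi^{(6)}$ induces $\varphi$ on $A$.
\end{lemma}
\begin{proof}
Parts 1 and 7 say that $\Phi^{(1)}$ refines $E$ and $\Phi^{(6)}$ refines $\Psi$. Parts 2--4 preserve $R$, and part 6 preserves $C$. Hence Lemma~\ref{lemtransport} applies to part 5: $\Phi^{(4)}$ and $\Phi^{(5)}$ are the two readings of flags in the spaces $V_e$, $A$, and $K'$. In particular $\Phi^{(5)}$ refines $\Psi$. Part 6 changes only steps of $\Psi$, each at most once, so it changes nothing. The same argument applies to part 2 in an unmarked row.

Now work in a marked row. There $\Phi^{(2)}$ contains $K$. The flag $\Phi^{(3)}$ contains $V_-$ and $V_-\oplus U$, because it agrees with $\Phi^{(4)}$ in dimensions $2$ and $6$. Apply Lemma~\ref{lemtransport} to the partial flags $(K)$ and $(V_-\subset V_-\oplus U)$. Their shortest permutation is $s_1s_2$. Thus $\Phi^{(2)}$ and $\Phi^{(3)}$ are obtained from the same flags in the pieces, listed in the orders
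\[
K,V_-,A',V_+\qquad\text{and}\qquad V_-,K,A',V_+.
\]
So $\Phi^{(2)}$ refines $E$, and again part 2 changes nothing.

Part 4 changes only the flag in $U$. It starts at $K\subset\tilde\varphi_1'\subset\tilde\varphi_2'\subset\tilde\varphi_3'=U$, where $\tilde\varphi'_u$ is the preimage of $\varphi'_u$, and it ends at $\varphi_1\subset\varphi_2\subset A$. It replaces the three proper subspaces in increasing order of dimension. This is possible exactly when $\varphi_u\subset\tilde\varphi'_u$ for all $u$, and the chain is then unique. These are the conditions defining $Z$.
\end{proof}

A letter $\{s_j\}$ of $\bI$, passing from $\Phi$ to $\Phi'$, defines a smooth $B$-stable divisor $\{\Phi=\Phi'\}$ in $X(\bI)$. Its line bundle is
\begin{equation}\label{eqdiv}
\Hom(\Phi'_j/\Phi_{j-1},\ \Phi_{j+1}/\Phi_j).
\end{equation}
These divisors meet transversally, and their intersections are the varieties of the words obtained by deleting letters. For $u\in\{1,2,3\}^m$, let $\cD_u$ be the intersection obtained by deleting all of parts 2 and 6, and the $u_i$th letter of part 4 in the $i$th marked row.

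\begin{lemma}\label{lemimage}
We have $\pi(\cD_u)=\overline{Y_y}$.
\end{lemma}
\begin{proof}
The image is the Schubert variety of the Demazure product of the remaining letters. In a marked row, what remains of part 4 is $s_4s_5$, or $s_3s_5=s_5s_3$, or $s_3s_4$. The reflections $s_4,s_5$ commute with $s_1,s_2$ and lie inside the piece $A'$ of $E$, so on the left they are absorbed by part 1. The reflections $s_3,s_4$ lie inside $A$, which $\sigma$ moves as a block, so on the right they are absorbed by part 7. Thus part 4 may be omitted altogether.

Let $\tau$ be the product of part 3. It permutes within rows, so $\len(\tau\sigma)=\len(\tau)+\len(\sigma)$. Moreover $\tau\sigma$ is the relative position of coordinate refinements of $E$ and $\Psi$. The Demazure product is therefore the longest element of the double coset of $(E,\Psi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmarray}]
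Take a slice $\Sigma$ as in (P2). Since $\cD_u$ is smooth and $B$-stable, it meets $X_\Sigma$ transversally. By Lemmas~\ref{lemimage} and~\ref{lemfiber}, the intersection is
\[
F_u=F\cap\cD_u=\prod_e\Fl(V_e)\times Z_{u_1}\times\dots\times Z_{u_m}.
\]
These are all the irreducible components of $F$. Each has dimension $\sum_e\dim\Fl(V_e)+3m$. Its codimension in $X_\Sigma$ is the number of links plus $m$. The two numbers are equal because the array has degree $2m$. So the only pairing in (P2) that can be nonzero is the one on the top homology of $F$, which has basis $[F_u]$.

The class of $F_v$ in $X_\Sigma$ is the product of the classes of the divisors defining $\cD_v$. By~\eqref{eqdiv} and Lemma~\ref{lemfiber}, the divisor of a link $(e,f)$ restricts on $F$ to $-(\beta_e+\alpha_f)$, with the stated convention on primes. The divisor of the $v_i$th letter of part 4 restricts to $\delta_{i,v_i}$. Integrating the product over $F_u$ gives the entry of~\eqref{eqform}, up to a sign independent of $u$ and $v$.
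\end{proof}

\section{Prescribing the polynomial}\label{secforms}

For a set $z$ of auxiliary variables, let $\int_zf$ be the coefficient in $f$ of the product of all these variables. It can be computed modulo their squares. It is also the integral over a product of projective lines with point classes $z$.

\begin{lemma}\label{lemforms}
Let $\ell$ be odd and $m\ge2$. For $1\le j\le r$ and $1\le i\le m$, let $\omega_{ji}$ be a linear form over $\FF_\ell$ in three variables $\xi_{i1},\xi_{i2},\xi_{i3}$. One can construct in polynomial time linear forms $L_1,\dots,L_b$, in the $\xi$'s and $b-m$ auxiliary variables $z$, such that $b=O(rm\log\ell)$ and
\[
\int_zL_1\cdots L_b\equiv2^{rm}\sum_{j=1}^r\prod_{i=1}^m\omega_{ji}\pmod\ell.
\]
Each form is a sum of at most three variables, with repetitions allowed. Each auxiliary variable occurs at most three times in all, and each $\xi$ occurs exactly once.
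\end{lemma}
\begin{proof}
\emph{Step 1: a sum of products.} Introduce auxiliary variables $v_{ji},g_{ji},u_{ji}$, with $i$ read modulo $m$. For fixed $j$,
\[
\int_{u_{j1},\dots,u_{jm}}\prod_i\bigl(v_{ji}u_{ji}+g_{ji}u_{j,i-1}\bigr)=\prod_iv_{ji}+\prod_ig_{ji}.
\]
Indeed, each $u_{ji}$ occurs exactly once only if we take all the first terms or all the second terms. Next,
\[
\int_g\ \prod_j\Bigl(\prod_iv_{ji}+\prod_ig_{ji}\Bigr)\cdot\prod_i\Bigl(\sum_jg_{ji}\Bigr)=\sum_j\prod_iv_{ji},
\]
since the last product must supply exactly the $g$'s missing from the first. Each quadratic factor splits modulo squares:
\[
2(vu+gu')=(v+u+g-u')(v+u-g+u').
\]
So, modulo the squares of the $v$'s, $2^{rm}\sum_j\prod_iv_{ji}$ is the integral of a product of linear forms.

\emph{Step 2: substitution.} If $f$ is multilinear and the $a_k$ do not involve $v$, then
\[
\int_vf(v)\prod_k(v_k+a_k)=f(a).
\]
Introduce $3m$ more auxiliary variables $w_{ik}$. Use this identity first to replace $v_{ji}$ by $\omega_{ji}(w)$, and then to replace $w$ by $\xi$. We obtain the required congruence, with $O(rm)$ terms in all. Each $\xi$ occurs once, with coefficient $1$, and there are $m$ more forms than auxiliary variables.

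\emph{Step 3: small forms.} Lift the coefficients to $\{0,\dots,\ell-1\}$. With $u,z',z''$ new variables, we have
\begin{align*}
L+(2c+\epsilon)z&=\int_u(L+\epsilon z+u+u)(u+cz)\qquad(\epsilon=0,1),\\
L+L'&=\int_u(L+u)(u+L'),\\
\int_zf(z,z)&=\int_{z',z''}(z'+z'')f(z',z'').
\end{align*}
The first identity removes a large coefficient in $O(\log\ell)$ steps. The second then splits the long sums. The third splits the occurrences of a variable that occurs more than three times. Each use increases both the number of forms and the number of auxiliary variables by one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmuniv}]
By~\eqref{eqG}, choose forms $\omega_{ji}$ in $\beta_i',\alpha_i',\alpha_i$ with $G(\omega_{ji})=PM_{ji}P^T$. Apply Lemma~\ref{lemforms} to them. We construct an array with polynomial $\prod_i\beta_i\cdot\int_zL_1\cdots L_b$.

Take an unmarked cell of dimension $3$ for each form, a cell of dimension $2$ for each auxiliary variable, and $m$ marked cells. A cell has four sides. The left and top sides carry $\alpha$, and the right and bottom sides carry $\beta$, with primes on the left and right sides of a marked cell. For each occurrence of a variable in a form, pair a side of the cell of the form with a side carrying that variable. No side is used twice. Pair each remaining side of a cell of a form, and the bottom of each marked cell, with a side of a new cell of dimension $1$. Place all these cells on a diagonal, in distinct rows and columns.

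We join paired sides by paths of cells of dimension $2$. For each left or right side in use, put a cell in its row, in a new column to the left or right of the whole diagonal. For each top or bottom side in use, do the same with a new row. If two paired sides have produced a new row and a new column, put a cell at their intersection. If they have produced two columns, add a new row with a cell in each of them. If they have produced two rows, add a new column in the same way. Every new row or column has exactly two cells, so no further links arise.

By $\int_z(a+z)(z+a')=a+a'$, each path contributes the sum of the classes on its two end sides. The cell of a form whose sides are paired with classes $a_1,\dots,a_4$ then contributes
\[
\int_{\Fl(\CC^3)}(a_1+\alpha)(a_2+\alpha)(a_3+\beta)(a_4+\beta)=a_1+a_2+a_3+a_4,
\]
which is that form. The bottom of the $i$th marked cell contributes $\beta_i$. So the array has $O(rm\log\ell)$ cells and degree $2m$, and
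\[
\Theta\equiv2^{rm}\sum_j\prod_i\beta_i\,\omega_{ji}\pmod\ell.
\]
Modulo $\ell$, the matrix~\eqref{eqform} is
\[
2^{rm}\sum_j\bigotimes_iG(\omega_{ji})=2^{rm}P^{\otimes m}M(P^{\otimes m})^T.
\]
Since $P$ is injective and $\ell$ is odd, its rank is $\rank M$. Theorem~\ref{thmarray} completes the proof.
\end{proof}

\section{Passage to the symmetric group}\label{secsym}

Let $\ell>N$, and let $a=(a_1,\dots,a_N)$ be integers with $0\le a_1<\dots<a_N<\ell$. For $\gamma\in\ZZ_{\ge0}^N$ with $\sum_j\gamma_j=\binom N2$, let $\lambda(\gamma,a)$ be the partition whose beads are the numbers $\ell\gamma_j+a_j$. We call $\gamma_j$ the \emph{height} of the bead. For fixed $a$, these are all the partitions with at most $N$ parts in one block of a symmetric group $S_{n(a)}$, and $n(a)\le N^2\ell$. For $z\in S_N$, write $\lambda(z,a)$ for the partition with heights $\gamma_j=N-z(j)$.

\begin{proposition}\label{proptransfer}
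For $y,z\in S_N$ we have $[S^{\lambda(y,a)}:D^{\lambda(z,a)}]=d_{yz}$. In the Grothendieck group,
\begin{equation}\label{eqexp}
[D^{\lambda(y,a)}]=\sum_\gamma c_y(\gamma)\,[S^{\lambda(\gamma,a)}],
\end{equation}
where the integers $c_y(\gamma)$ do not depend on $a$. The coefficient of $[S^{\lambda(z,a)}]$ is $c_{yz}$.
\end{proposition}
\begin{proof}
The alcove of $\lambda(\gamma,a)$ depends only on $\gamma$. By (D1) and (D2), the decomposition matrix on these partitions does not depend on $a$. Inverting it gives~\eqref{eqexp}.

The alcoves of the $\lambda(z,a)$ are those around the special point with bead coordinates $\ell(N-1,\dots,1,0)$. They form a coset $xW'$ of a standard parabolic subgroup $W'\cong S_N$, with $x$ shortest in the coset. The partition $\lambda(z,a)$ corresponds to $xz$: exchanging the residues $a_j,a_{j+1}$ crosses a wall, and $z=1$ is separated from the fundamental alcove by the fewest hyperplanes.

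All these alcoves are dominant. So for $1\ne u\in S_N$, every element of $uxW'$ is longer than $x$. Hence $uxy\not\le xz$, and only the term $u=1$ survives in (D2). The union of the cells of the affine flag variety indexed by $xW'$ is the product of an affine space and $\Fl(\CC^N)$, compatibly with the cells. It is open in its closure. By (P3), the parity sheaf labeled $xz$ restricts there to the pullback of $\mathcal E_z$, up to a shift. So $d^{\rm aff}_{xy,xz}=d_{yz}$.

Finally, the decomposition matrix is triangular for the Bruhat order by (D2), and $xW'$ is an interval in this order. Inversion therefore commutes with restriction to $xW'$.
\end{proof}

We fix the following data for the rest of the proof. Given $\cL\in\PSPACE$ and a string $x$, take $M_0,M_1$ from Lemma~\ref{lemrank}. For an odd prime $\ell$, Theorem~\ref{thmuniv} gives pairs $(\bI_0,y_0)$ and $(\bI_1,y_1)$ with
\begin{equation}\label{eqtest}
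x\in\cL\iff\mult_{y_1}(\bI_1)\le\mult_{y_0}(\bI_0).
\end{equation}
The parameters $N$ and $|\bI|$ are bounded by a polynomial in $|x|$ and $\log\ell$. We can therefore find in polynomial time a prime $\ell$, polynomially bounded in $|x|$, such that both pairs satisfy
\begin{equation}\label{eqell}
\ell>2N^4+2|\bI|.
\end{equation}
When $q$ is given we also take $\ell>q$. All the partitions $\lambda(\gamma,a)$ then have polynomial size, less than $\ell^2$. Below, $(\bI,y)$ denotes either pair.

\section{Formal characters}\label{secchar}

\begin{proof}[Proof of Theorem~\ref{thmchar}]
\emph{Step 1: a residue sequence for each letter.} Let $f_t$ be the linear operator on sets of $N$ beads that moves one bead of residue $t$ up by one into a vacant position, summed over all ways to do so. This adds a box of residue $t+1-N$. A product of the $f_t$, applied to the empty partition, therefore counts the standard tableaux with a given residue sequence and at most $N$ rows.

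Suppose the residues $a_1,\dots,a_N$ are consecutive, and let $I$ be a letter permuting $j,\dots,j+d-1$, where $d=2$ or $3$. Put $t=a_j$. Apply the following operators in the order listed.
\begin{enumerate}
\item[(i)] For $p=a_N,\dots,a_{j+d}$ in turn, apply $f_p,\dots,f_{p+d-2}$.
\item[(ii)] Apply $f_t,f_{t+1}$ if $d=2$, and $f_t,f_{t+1},f_{t+1},f_{t+2},f_{t+3},f_{t+2}$ if $d=3$.
\item[(iii)] For $p=a_{j-1},\dots,a_1$ in turn, apply $f_p,\dots,f_{p+d-2}$.
\end{enumerate}
Steps (i) and (iii) advance single beads by $d-1$. Step (ii) collects $d$ beads at one residue and then separates them in all possible orders. Beads of distinct heights do not obstruct each other, so
\[
\lambda(z,a)\ \longmapsto\ (d-1)\sum_{w\in W_I}\lambda(zw,\,a+d-1),
\]
where $a+d-1$ is obtained by adding $d-1$ to every entry.

\emph{Step 2: the whole sequence.} Put $a^0=(0,\dots,N-1)$. Let $\bi$ be the ladder sequence of $\lambda(1,a^0)$, followed by the sequences of Step~1 for the letters of $\bI$. Let $a$ be the final list of residues. By~\eqref{eqell}, $a_N<\ell$, so no bead changes height after the ladder sequence.

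By (D3), the ladder sequence produces a known positive multiple of $\lambda(1,a^0)$, together with partitions $\nu\triangleleft\lambda(1,a^0)$. Those with more than $N$ parts can be ignored. None is of the form $\lambda(z,a^0)$, since these all dominate $\lambda(1,a^0)$. So the heights of $\nu$, in decreasing order, differ from $(N-1,\dots,0)$.

Permuting $N$ consecutive residues changes a partial sum of the beads by less than $N^2<\ell$. Thus no partial sum of the heights of $\nu$ exceeds the corresponding partial sum of $(N-1,\dots,0)$, and one is smaller. For the same reason, no partition produced from $\nu$ by the rest of $\bi$ dominates $\lambda(y,a)$. By (D1), such partitions do not occur in~\eqref{eqexp}.

Proposition~\ref{proptransfer} and~\eqref{eqmult} now give
\[
\dim D^{\lambda(y,a)}_\bi=\kappa\sum_zc_{yz}\chi_\bI(z)=\kappa\mult_y(\bI),
\]
where $\kappa$ is the product of the ladder factorials and a known power of $2$. So two values of the formal character decide~\eqref{eqtest}.

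\emph{Step 3: the upper bound.} Choose the least $k$ with $\ell^k\ge n!$. The eigenvalues of the Jucys--Murphy elements lie in $\FF_\ell$, so the projection onto the $\bi$-eigenspace is
\[
e(\bi)=\prod_{j=1}^n\bigl(1-(J_j-i_j)^{(\ell-1)\ell^k}\bigr).
\]
Then $\dim D^\lambda_\bi$ is the rank of the matrix $(\langle e(\bi)e_t,e_{t'}\rangle)$, where $e_t,e_{t'}$ run over the standard polytabloids. By repeated squaring, this matrix is obtained with polynomially many operations on explicit matrices of exponential size. Its entries are therefore computable in polynomial space. The rank of a matrix is computable in space polylogarithmic in its size~\cite{Mul}, which completes the proof.
\end{proof}

\section{Dimensions and decomposition numbers}\label{secdim}

We recover the coefficients of~\eqref{eqexp} from dimensions by varying $a$. Fix an integer $Q\ge1$, and put $g=N\bigl(\binom N2+1\bigr)\le N^3$. Consider the $g$ functions
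\[
\psi_{h,k}(t)=\frac{[\ell h+t]^k}{[\ell h+t]!},\qquad0\le h\le\binom N2,\quad0\le k<N.
\]

\begin{lemma}\label{leminterp}
These functions are linearly independent on any set of $g$ consecutive integers $t\ge N$.
\end{lemma}
\begin{proof}
The quotient $[b]!/[b-k]!$ is a polynomial of degree $k$ in $[b]$. So the $\psi_{h,k}$ span the same space as the functions $1/[p+t]!$, where $p=\ell h-k$ takes $g$ distinct values. Let $t^*$ be the largest integer in the set. Then $[p+t^*]!/[p+t]!$ is a polynomial of degree $t^*-t$ in $[p+t^*]$. The numbers $[p+t^*]$ are distinct. After rescaling and a triangular change of basis, the matrix of values is an invertible Vandermonde matrix.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmdim}]
In each case we show that $\mult_y(\bI)$ is the quotient of a $\GapP$ function of $x$ by a positive integer computable in polynomial time. Then~\eqref{eqtest} puts $\cL$ in $\PP$. Note that $\chi_\bI(z)$ is a $\GapP$ function by its definition.

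\emph{Parts (c) and (d).} We have
\[
c_{yz}=\sum_{y=z_0<z_1<\dots<z_k=z}(-1)^k\,d_{z_0z_1}\cdots d_{z_{k-1}z_k},
\]
and every chain has $k\le\binom N2$. Together with~\eqref{eqmult} and the closure properties of $\GapP$, this proves (d). Here we use the fixed odd prime $\ell$ in~\eqref{eqtest}; condition~\eqref{eqell} is not needed. For (c), choose $\ell$ as in~\eqref{eqell} and use Proposition~\ref{proptransfer} to write each $d_{zz'}$ as a decomposition number.

\emph{Parts (a) and (b).} For (a), put $Q=1$ and $f(a)=\dim D^{\lambda(y,a)}$. For (b), let $e$ be the order of $q$ modulo $\ell$, and put $Q=q^e$ and $f(a)=\dim D_Q^{\lambda(y,a)'}$. By (G3), this $f(a)$ is a value of the function in (b), at a partition of size $e\,n(a)$, divided by an explicit integer. In both cases~\eqref{eqexp}, (G1), and (G2) give
\begin{equation}\label{eqf}
\frac{Q^{\binom N3}f(a)}{[n(a)]!}=\sum_\gamma c_y(\gamma)\,\epsilon(\gamma)\,\det\bigl(\psi_{\gamma_j,N-k}(a_j)\bigr)_{1\le j,k\le N}.
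\end{equation}
Here $\epsilon(\gamma)$ is the sign of the permutation that sorts the beads into decreasing order. It does not depend on $a$.

Let $\mathcal A_j=\{N+(j-1)g,\dots,N+jg-1\}$. By~\eqref{eqell}, every $a\in\mathcal A_1\times\dots\times\mathcal A_N$ satisfies $0\le a_1<\dots<a_N<\ell$. For $0\le p<N$, Lemma~\ref{leminterp} gives a function $\theta_{j,p}:\mathcal A_j\to\QQ$ with
\[
\sum_{t\in\mathcal A_j}\theta_{j,p}(t)\,\psi_{h,k}(t)=\begin{cases}1&\text{if }h=k=p,\\0&\text{otherwise.}\end{cases}
\]
These functions are computable in polynomial time by inverting $g\times g$ rational matrices.

Fix $z\in S_N$. Multiply~\eqref{eqf} by $\prod_j\theta_{j,N-z(j)}(a_j)$ and sum over $a$. Only the heights $\gamma_j=N-z(j)$ survive. In their determinant only the term indexed by $z$ survives, and its sign cancels $\epsilon(\gamma)$. The result is $c_{yz}$. Hence
\[
\mult_y(\bI)=\sum_{z\in S_N}\ \sum_{a\in\mathcal A_1\times\dots\times\mathcal A_N}\chi_\bI(z)\,\frac{Q^{\binom N3}f(a)}{[n(a)]!}\,\prod_{j=1}^N\theta_{j,N-z(j)}(a_j).
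\]
There are polynomially many numbers $\theta_{j,p}(t)$ and polynomially many values of $n(a)$. So all denominators, including those from (G3), divide one positive integer computable in polynomial time. After multiplication by this integer, the right side is in $\GapP$ if the function in (a), respectively (b), is.
\end{proof}

\section{Further directions and limitations}\label{secfurther}

\begin{itemize}
\item \emph{Fixed characteristic.} Theorem~\ref{thmuniv} holds for each odd prime, but Proposition~\ref{proptransfer} needs $\ell>N$. Our results on $S_n$ and $\GL_n(\FF_q)$ therefore concern rules that are uniform in $\ell$. We do not exclude a rule for one fixed characteristic.
\item \emph{Stronger reductions.} For dimensions and decomposition numbers we use sums of exponentially many values. We have not proved that these functions are $\PSPACE$-hard under polynomial-time reductions, as the formal characters are.
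\item \emph{The prime $2$.} Theorem~\ref{thmarray} holds in every characteristic. The factorization in Lemma~\ref{lemforms} requires $\ell\ne2$, and we have not proved Theorem~\ref{thmuniv} for $\ell=2$.
\item \emph{Bases of Specht modules.} The obstruction concerns only the simple quotients. It does not bear on the other question of~\cite{And}, which asks for a basis of $S_q^\lambda$ consisting of the tableau vectors $e_T$.
\end{itemize}

\end{document}
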